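# The fundamental lemma for twisted endoscopy: weighted orbital integrals over an arbitrary non-archimedean local field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weighted fundamental lemma for twisted endoscopy, for all elements of the spherical Hecke algebras, with no condition on the characteristic or the residue characteristic. The unweighted case extends the theorem of Lemaire, Mœglin and Waldspurger to all local function fields, even when the characteristic divides the order of the twist. The weighted case uses the local stabilization theorem of Mœglin and Waldspurger, whose last hypothesis has been established by Halleck-Dubé.

## 1. Introduction

**1.1.** — Lemaire and Waldspurger [LW] proved the twisted fundamental lemma for the unit element when the endoscopic group is a torus. Combined with [LMW], this gives the twisted fundamental lemma for all spherical functions over every finite extension of $\mathbb Q_p$. Their theorem leaves out local function fields, and it concerns orbital integrals without weight. We remove both limitations.

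**1.2.** — The weighted fundamental lemma was conjectured by Arthur [A3, 5.1] for the unit element. In large residue characteristic, Waldspurger reduced its twisted form to two statements on Lie algebras (see [W2] and the account in [HD]). Chaudouard and Laumon [CL] proved the first in the split case, and Halleck-Dubé [HD] recently proved both, under hypotheses on $p$. Halleck-Dubé records as unknown whether one can pass from large $p$ to all $p$, as Hales [H] did for ordinary endoscopy without weight. For base change, non-invariant identities for spherical functions were studied by Labesse [La].

Over function fields, the unweighted lemma for ordinary endoscopy is due to Casselman, Cely and Hales [CCH] and to Wang [Wg], under restrictions on $p$. Henniart and Lemaire [HL] treated automorphic induction by close fields. The closest work is that of Bartling and Ito [BI], who prove the unweighted lemma for ordinary endoscopy and for base change in every positive characteristic. They suggest that their method should extend to the twisted and weighted case. The use of close fields for twisted endoscopy was also proposed in [LMW, 1.3].

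**1.3.** — Let $F$ be any non-archimedean local field and $(G,\tilde G,\omega)$ an unramified triple over $F$. Let $\tilde M$ be a Levi space and $\mathbf M'$ an unramified elliptic endoscopic datum for $\tilde M$. We prove that for every spherical function $f$ and every strongly $\tilde G$-regular $\delta\in\tilde M'(F)$,
$$J^{\tilde G}_{\tilde M}(\mathbf M',\delta,f)=\sum_{s}\iota(s)\,e_s(\delta)\,SJ^{\tilde G'(s)}_{\tilde M'}(\delta,b_s(f)).\tag{1}$$
The left side is the endoscopic combination of weighted orbital integrals of $f$. On the right are the stable weighted orbital integrals on the endoscopic spaces $\tilde G'(s)$ with Levi space $\tilde M'$. The factor $e_s(\delta)$ only records a change of $L$-embedding. For $\tilde M=\tilde G$ there is one term, and (1) says that $b(f)$ is a transfer of $f$.

In characteristic $p$ the left side needs a definition. The usual normalizing factor $d(\theta)$ may vanish, and a stable class may contain uncountably many rational classes. In section 2 we replace the sum over rational classes by an integral over a smooth variety, in the spirit of [FLN]. In characteristic zero this gives the usual expression.

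**1.4.** — Section 3 treats characteristic zero. The invariant weighted orbital integrals are stabilized in [MW] for every $p$, although the proof uses the weighted fundamental lemma only for large $p$. For a spherical function, the passage from invariant to non-invariant integrals is given by explicit elements of the Hecke algebras of the Levi subgroups. We stabilize these elements by a count on the dual group, which is a local counterpart of Arthur's identity [A2]. The theorem of [LW] and [LMW], applied to each Levi space, then gives (1).

**1.5.** — Section 4 passes to characteristic $p$ by the method of close fields of Deligne [D] and Kazhdan [K]. This is where we need (1) over very ramified extensions of $\mathbb Q_p$ with $p$ fixed. We use an ultraproduct variant of the ring introduced by Li-Huerta [LH] and used in [BI]. In place of the affine Springer fibres of [BI], we use a lemma on integration over smooth schemes, which applies whether or not centralizers are smooth.

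**1.6.** — For $\tilde M=\tilde G$, the only form of the fundamental lemma that we use is the theorem of [LW] and [LMW]. For $\tilde M\neq\tilde G$ we also use [MW, II.1.16]. That theorem is proved in [MW] assuming the weighted fundamental lemma for the unit element in large residue characteristic, which is supplied by the preprint [HD].

## 2. The objects and the statement

### 2.1. The hypotheses

Let $F$ be a non-archimedean local field with integers $\mathfrak o$, uniformizer $\varpi$, and residue field $k$ of order $q$ and characteristic $p$. Let $F_s$ be a separable closure, $\Gamma\supset W_F\supset I_F$ the Galois, Weil and inertia groups, and $\phi$ a Frobenius element. We are given:

- a reductive $\mathfrak o$-group scheme $G$ with a pinning $\mathcal E=(B,T,\{E_\alpha\})$ defined over $\mathfrak o$, and Weyl group $W$;
- an automorphism $\theta$ of $G$, of finite order, preserving $\mathcal E$;
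- a cocycle $z$ of $\mathrm{Gal}(F^{\rm nr}/F)$ in $Z(G)(\mathfrak o^{\rm nr})$, which defines the twisted space $\tilde G=G\epsilon$ over $\mathfrak o$ by $\mathrm{Int}_\epsilon=\theta$ and $\sigma(\epsilon)=z(\sigma)\epsilon$;
- an element $a\in Z(\hat G)$.

Put $K=G(\mathfrak o)$ and $\tilde K=\tilde G(\mathfrak o)$, which is non-empty by Lang's theorem. For $y\in Z(\hat G)$, let $\lambda_y$ be the character of $G(F)$ attached to the unramified cocycle $\phi\mapsto y$. Put $\tilde\lambda_y(g\kappa)=\lambda_y(g)$ for $\kappa\in\tilde K$. We set $\omega=\lambda_a$ and assume it trivial on $Z(G;F)^\theta$. In characteristic zero these are the hypotheses of [LW, 2.1].

Let $\mathcal H(G)$ be the algebra of regular functions on $\hat G\phi\subset{}^LG$ that are invariant under $\hat G$-conjugation. By the Satake isomorphism, $f\in\mathcal H(G)$ defines a spherical function on $G(F)$. Its convolution on the right with $\mathbf 1_{\tilde K}$ is a function on $\tilde G(F)$, again written $f$. The constant term $f_L$ along a Levi subgroup is the restriction of $f$ to $\hat L\phi$.

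Fix a standard parabolic space $\tilde P=\tilde MU$, with $\tilde M=M\epsilon$. Fix a Euclidean structure on $X_*(T)\otimes\mathbb R$ invariant under $W$, $\Gamma$ and $\theta$. It gives measures on the spaces $\mathcal A^{\tilde G}_{\tilde L}$. Arthur's weight $v_{\tilde M}(g)$ is the volume of the convex hull of the projections to $\mathcal A_{\tilde M}^{\tilde G}$ of the points $-H_{\tilde Q}(g)$, where $\tilde Q$ runs over the parabolic spaces with Levi component $\tilde M$. Haar measures on $G(F)$, $M(F)$, $U(F)$ give volume $1$ to the $\mathfrak o$-points.

Put
$$Z_M=Z(\hat M)^{\Gamma,\hat\theta,\circ},\qquad A_M^G=Z_M/(Z_M\cap Z(\hat G))=Z(\hat M)^{\Gamma,\hat\theta}/Z(\hat G)^{\Gamma,\hat\theta}.$$

### 2.2. Endoscopic data

An unramified endoscopic datum $\mathbf M'$ for $(\tilde M,\omega)$ can be represented by elements $s_0\in\hat T\hat\theta$ and $h\in\hat M\phi$ with $s_0h=ahs_0$. Here $\hat M'$ is the connected centralizer of $s_0$ in $\hat M$, and $h$ preserves a pinning of $\hat M'$ with Borel pair $(\hat B\cap\hat M',\hat T^{\hat\theta,\circ})$. We assume $\mathbf M'$ elliptic, that is, $Z(\hat M')^{\Gamma,\circ}=Z_M$.

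Let $M'$ be the pinned $\mathfrak o$-group dual to $(\hat M',h)$, and $T'$ its maximal torus. Over $\mathfrak o^{\rm nr}$ we have a map $\xi:T\to T/(1-\theta)T=T'$. The endoscopic space is $\tilde M'=M'\epsilon'$, where $\epsilon'$ commutes with $M'$ and $\sigma(\epsilon')=\xi(z(\sigma))\epsilon'$. Define $\tilde\xi:\tilde T=T\epsilon\to\tilde T'=T'\epsilon'$ by $\tilde\xi(t\epsilon)=\xi(t)\epsilon'$. The group $W^\theta$ acts on $\tilde T'$, fixing $\epsilon'$, and $\tilde\xi$ is Galois equivariant up to $W_M^\theta$. We transport the Euclidean structure from the $\theta$-invariants by $\xi$.

For $s\in s_0A_M^G$, let $\hat G'(s)$ be the connected centralizer of $s$ in $\hat G$. Choose $x_s\in Z(\hat M')$ such that $h_s=x_sh$ preserves a pinning of $\hat G'(s)$ extending that of $\hat M'$. We take $x_s=1$ if $M=G$. As above, we obtain a space $\tilde G'(s)$ satisfying 2.1 with $\theta=1$ and $a=1$, and $\tilde M'$ is a standard Levi space of it. Define $b_s:\mathcal H(G)\to\mathcal H(G'(s))$, a function $e_s$ on $\tilde M'(F)$, and a coefficient $\iota(s)$ by
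$$b_s(f)(g\phi)=f(gh_s),\qquad e_s=\tilde\lambda_{x_s}^{-1},\qquad \iota(s)=[Z_M\cap Z(\hat G'(s)):Z_M\cap Z(\hat G)]^{-1}.$$
We read $1/\infty$ as $0$. Thus $\iota(s)\ne0$ exactly when the datum $\mathbf G'(s)$ is elliptic, which happens for finitely many $s$. In that case $\iota(s)^{-1}$ is the degree of the isogeny $A_M^G\to A_{M'}^{G'(s)}$. This is the coefficient $i_{\tilde M'}(\tilde G,\tilde G'(s))$ of [MW, II.1.12].

### 2.3. The variety attached to a stable class

For $\gamma\in\tilde G$, divide $\det(t-\mathrm{Ad}\,\gamma\mid\mathfrak g)$ by the monic polynomial $\det(t-\theta\mid\mathfrak t)$. Let $D^G(\gamma)$ be the value of the quotient at $t=1$. This is a conjugation-invariant regular function on $\tilde G$. On $\tilde T$ it equals $\det(1-\mathrm{Ad}\,\gamma\mid\mathfrak g/\mathfrak t)$, and it descends to $\tilde T'$. In Lemma 1, the subscript "reg" denotes the locus where $D^M$ is invertible.

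**Lemma 1.** *Over $\mathfrak o^{\rm nr}$, the map $Y=M\times^T\tilde T_{\rm reg}\to\tilde M_{\rm reg}$, $(m,\tau)\mapsto m\tau m^{-1}$, is a torsor under $W_M^\theta$.*

*Proof.* The group $W_M^\theta$ acts through its Tits representatives, which are fixed by $\theta$. The map is étale, since $1-\mathrm{Ad}\,\tau$ is invertible on $\mathfrak m/\mathfrak t$. It remains to consider geometric fibres. The fibre over $\gamma$ is the set of $\gamma$-stable Borel pairs of $M$.

By [St, 7.2], $\gamma$ stabilizes a Borel subgroup. So we may assume $\gamma=n\tau$, with $n$ in the unipotent radical $N$ of $B\cap M$ and $\tau\in\tilde T$. Then $D^M(\tau)=D^M(\gamma)\ne0$. The filtration of $N$ by height shows that $n'\mapsto n'^{-1}\mathrm{Int}_\tau(n')$ is a bijection of $N$. Hence $\gamma$ is conjugate to $\tau$, and $\tau$ fixes no non-trivial element of $N$.

By the Bruhat decomposition, the $\tau$-stable Borel subgroups are therefore the $w(B\cap M)$ with $w\in W_M^\theta$. For the same reason, $T$ is the only $\tau$-stable maximal torus in each of them. So $W_M^\theta$ acts simply transitively on the fibre. ∎

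Let $R$ be either $F$ or the henselian local ring of 4.2. We call $\delta\in\tilde M'(R)$ *strongly $\tilde G$-regular* if it is conjugate, over a finite étale local Galois extension $R'$ of $R$, to an element $\mu\in\tilde T'(R')$ such that, over the residue field,
$$D^G(\mu)\neq0\quad\text{and}\quad w\mu\ne\mu\ \text{ for all } w\in W^\theta\smallsetminus\{1\}.$$
In characteristic zero this is the usual notion. We write $D^G(\delta)=D^G(\mu)$ and $D^M(\delta)=D^M(\mu)$.

If a root of $G'(s)$ took the value $1$ at $\mu$, its reflection would fix $\mu$. Hence $\delta$ is also strongly $\tilde G'(s)$-regular for every $s$. Let $T_\delta$ be its centralizer in $M'$, a maximal torus.

**Lemma 2.** *The conjugates of $\tilde\xi^{-1}(\mu)$ form a smooth closed $R$-subscheme $X_\delta$ of $\tilde M$, whose normal bundle is canonically the trivial bundle with fibre $\mathrm{Lie}\,T_\delta$. The map $(\gamma,u)\mapsto u^{-1}\gamma u$ is a closed immersion $X_\delta\times U\to\tilde G$.*

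*Proof.* The map $Y\to\tilde T'$ is smooth, since $(1-\theta)T$ is a torus. Let $Y_\mu$ be its fibre at $\mu$. The translates of $Y_\mu$ under $W_M^\theta$ are pairwise disjoint. By Lemma 1, $Y_\mu$ maps isomorphically onto a closed subscheme of $\tilde M_{\rm reg}$ over $R'$. On this subscheme $D^M$ is a constant unit, so it is closed in $\tilde M$. It depends only on the orbit $W_M^\theta\mu$, which is Galois stable, so it descends to $R$.

The normal bundle is that of $Y_\mu$, namely $\mathrm{Lie}\,T'\simeq\mathrm{Lie}\,T_\delta$. The identification is Galois equivariant because $\mu$ has trivial stabilizer.

Finally, $D^G$ is a unit on $X_\delta$, so $1-\mathrm{Ad}\,\gamma$ is invertible on $\mathrm{Lie}\,U$. Filtering $U$ by subgroups with vector quotients, we see that $X_\delta\times U$ maps isomorphically onto the closed subscheme $X_\delta U$ of $\tilde P$. ∎

Invariant top forms on $M$ and on $T_\delta$ thus give a nowhere vanishing top form on $X_\delta$. For $R=F$, a Haar measure on $T_\delta(F)$ therefore determines a measure $d\gamma$ on $X_\delta(F)$. We use the same Haar measure on $T_\delta(F)$ in all the integrals attached to $\delta$.

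### 2.4. The transfer factor

Let $\gamma\in X_\delta(F)$. Its lift to $Y_\mu$ is a $\gamma$-stable Borel pair $(B_\gamma,T_\gamma)$ of $M$ over $F_s$, with $T_\gamma$ defined over $F$. Choose $g\in M_{\rm SC}(F_s)$ carrying this pair to $(B\cap M,T)$, and write $\gamma=\nu\, g^{-1}\epsilon g$ with $\nu\in T_\gamma(F_s)$. Choose $a$-data $a_\alpha$ and $\chi$-data $\chi_\alpha$ for the indivisible restricted roots of $T_\gamma$. Write $h=yh_{\rm sc}$, with $y\in Z(\hat M)$ and $h_{\rm sc}$ coming from $\hat M_{\rm SC}\phi$. The normalized transfer factor of [MW, I.2.2, I.6.3] is
$$\Delta(\delta,\gamma)=\prod_\alpha\chi_\alpha(x_\alpha)\cdot\tilde\lambda_y(\gamma)\cdot\big\langle (V,\nu_{\rm ad}),(t,s_{0,\rm ad})\big\rangle^{-1}.\tag{1}$$
We need only the following description of its terms.

- The product runs over Galois orbits of indivisible restricted roots. According to the type of $\alpha$ and to $s_0$, the element $x_\alpha$ is one of
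$$1,\quad \frac{N\alpha(\nu)-1}{a_\alpha},\quad \frac{N\alpha(\nu)^2-1}{a_\alpha},\quad N\alpha(\nu)+1.$$
The numerators are, up to sign, products of factors of $D^M(\gamma)$.
- The cocycle $V$ is $V(\sigma)=r(\sigma)\,n(\sigma)\,g^{-1}\sigma(g)\in T_{\gamma,\rm sc}$. Here $r(\sigma)$ is a product of values of coroots at the $a$-data, and $n(\sigma)$ is a Tits representative for the pinning $g^{-1}\mathcal Eg$.
- The cocycle $t:W_F\to\hat T_{\gamma,\rm sc}$ is built from $h_{\rm sc}$, Tits representatives, and the cochains of [LS, 2.5]. The latter are given by group-theoretic formulas in $W_F$, involving the $\chi_\alpha$ viewed as characters of subgroups of $W_F$.
- The bracket is the pairing of [KS, A.3] for the complex $T_{\gamma,\rm sc}\xrightarrow{1-\theta}T_{\gamma,\rm ad}$.

In characteristic $p$ we define $\Delta$ by the same formula. We show in 4.5 that it is meaningful and independent of the choices.

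### 2.5. The statement

For $f\in\mathcal H(G)$ and $\delta\in\tilde M'(F)$ strongly $\tilde G$-regular, put
$$J^{\tilde G}_{\tilde M}(\mathbf M',\delta,f)=\frac{|D^G(\delta)|^{1/2}}{|D^M(\delta)|}\int_{X_\delta(F)}\int_{U(F)}\Delta(\delta,\gamma)\,f(u^{-1}\gamma u)\,v_{\tilde M}(u)\,du\,d\gamma.\tag{1}$$
By Lemma 2 of 2.3, the integrand has compact support.

Suppose $\theta=1$ and $a=1$. The principal datum $\mathbf M$ is given by $s_0=1$ and $h=\phi$. For it $\tilde M'=\tilde M$ and $\Delta=1$, and we take $x_1=1$. Following Arthur, define by induction on $\dim G$
$$SJ^{\tilde G}_{\tilde M}(\delta,f)=J^{\tilde G}_{\tilde M}(\mathbf M,\delta,f)-\sum_{s\in A_M^G,\ s\ne1}\iota(s)\,e_s(\delta)\,SJ^{\tilde G'(s)}_{\tilde M}(\delta,b_s(f)).\tag{2}$$

**Theorem.** *Let $F$ be any non-archimedean local field, and let $(G,\tilde G,\omega)$, $\tilde M$ and $\mathbf M'$ be as in 2.1 and 2.2. For every $f\in\mathcal H(G)$ and every strongly $\tilde G$-regular $\delta\in\tilde M'(F)$,*
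$$J^{\tilde G}_{\tilde M}(\mathbf M',\delta,f)=\sum_{s\in s_0A_M^G}\iota(s)\,e_s(\delta)\,SJ^{\tilde G'(s)}_{\tilde M'}(\delta,b_s(f)).$$

### 2.6. Comparison with the usual integrals

Suppose $F$ has characteristic zero. Put $d(\theta)=|\det(1-\theta\mid\mathfrak t/\mathfrak t^\theta)|$. For $\gamma\in X_\delta(F)$, let $M^\gamma$ be its centralizer and $M_\gamma$ the identity component. Give $M_\gamma(F)$ the measure for which $\mathfrak m_\gamma\to\mathrm{Lie}\,T_\delta$ preserves measures. The usual weighted orbital integral is
$$J^{\tilde G}_{\tilde M}(\gamma,\omega,f)=\big(d(\theta)|D^G(\gamma)|\big)^{1/2}\int_{M_\gamma(F)\backslash G(F)}\omega(g)f(g^{-1}\gamma g)v_{\tilde M}(g)\,dg.$$

**Lemma.** *With $\gamma$ running over the $M(F)$-conjugacy classes in $X_\delta(F)$,*
$$J^{\tilde G}_{\tilde M}(\mathbf M',\delta,f)=d(\theta)^{1/2}\sum_\gamma[M^\gamma(F):M_\gamma(F)]^{-1}\Delta(\delta,\gamma)\,J^{\tilde G}_{\tilde M}(\gamma,\omega,f).\tag{1}$$

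*Proof.* We have $\mathfrak m=\mathfrak m_\gamma\oplus(1-\mathrm{Ad}\,\gamma)\mathfrak m$, and the second summand is the tangent space to $X_\delta$. So the map $m\mapsto m^{-1}\gamma m$ from $M_\gamma(F)\backslash M(F)$ to $X_\delta(F)$ has Jacobian $d(\theta)|D^M(\gamma)|$. It covers the class of $\gamma$ exactly $[M^\gamma(F):M_\gamma(F)]$ times. Now use $\Delta(\delta,m^{-1}\gamma m)=\omega(m)\Delta(\delta,\gamma)$ and the Iwasawa decomposition $g=mu\kappa$ with $\kappa\in K$, for which $v_{\tilde M}(g)=v_{\tilde M}(u)$. ∎

For $\tilde M=\tilde G$, the right side of (1) is the endoscopic integral of [LW, 1.3].

**Remark.** Suppose $F$ has characteristic $p$. If $T^\theta$ is smooth, as it is for ordinary endoscopy and base change, the orbit maps are submersive. Then 2.5(1) is again a finite combination of weighted orbital integrals. Otherwise an integral is needed. For example, let $G=\mathbb G_m$, $\theta(x)=x^{-1}$ and $p=2$. Then $X_\delta=\tilde G$, and its rational classes are indexed by the uncountable group $F^\times/F^{\times2}$. Each has measure zero. ■

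## 3. The case of characteristic zero

### 3.1. Reduction to a unitary character

In this section $F$ has characteristic zero. Let $y\in Z(\hat G)$. Replacing $h$ by $yh$ replaces $a$ by $\hat\theta(y)y^{-1}a$. It multiplies $\Delta$ by $\tilde\lambda_y(\gamma)$ and replaces $b_s(f)$ by $b_s(\tilde\lambda_yf)$. So the theorem for $(yh,f)$ is the theorem for $(h,\tilde\lambda_yf)$.

Write $|\omega|=e^{\langle\lambda,H_G(\cdot)\rangle}$. The form $\lambda$ vanishes on $\mathcal A_G^\theta$, so it lies in $(1-\theta)\mathcal A_G^*$. A suitable $y$ therefore makes $\omega$ unitary, which we now assume.

### 3.2. The results used

Let $\mathcal L(\tilde M)$ be the set of Levi spaces containing $\tilde M$. Each $\tilde L\in\mathcal L(\tilde M)$ is $K$-conjugate to a standard one, so it satisfies 2.1. Its dual group $\hat L$ is the centralizer in $\hat G$ of the subtorus $Z_L$ of $Z_M$. The invariant integrals are defined inductively [MW, II.1.6] by
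$$J^{\tilde G}_{\tilde M}(\gamma,\omega,\psi)=\sum_{\tilde L\in\mathcal L(\tilde M)}I^{\tilde L}_{\tilde M}(\gamma,\omega,\varphi_{\tilde L}(\psi)).\tag{1}$$
The map $\varphi_{\tilde L}$ is recalled in 3.3. Define $I^{\tilde G}_{\tilde M}(\mathbf M',\delta,\psi)$ by the right side of 2.6(1), with $I$ in place of $J$. When $\theta=1$ and $a=1$, write $SI^{\tilde G}_{\tilde M}(\delta,\cdot)$ for the stable distribution denoted $S^{\tilde G}_{\tilde M}(\delta,\cdot)$ in [MW, II.1.10]. We use two theorems.

**(FL)** [LW], [LMW, 2.8]. *For every unramified endoscopic datum and every $f\in\mathcal H(G)$, the function $b(f)$ is a transfer of $f$ for the normalized transfer factor.*

**(S)** [MW, II.1.10, II.1.12, II.1.16], with [HD]. *For every $p$-adic field $F$ and every $\psi\in C_c^\infty(\tilde G(F))$,*
$$I^{\tilde G}_{\tilde M}(\mathbf M',\delta,\psi)=\sum_s\iota(s)\,S^{\mathbf G'(s)}_{\mathbf M'}(\delta,\psi^{\mathbf G'(s)}).$$
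*Here $\psi^{\mathbf G'(s)}$ is a transfer of $\psi$. The distribution $S^{\mathbf G'(s)}_{\mathbf M'}$ is $SI$ computed with auxiliary data for $\mathbf G'(s)$, and it does not depend on these data.*

For $\tilde M=\tilde G$, the theorem of 2.5 is (FL), by 2.6.

We make (S) explicit for spherical functions. Take as auxiliary data for $\mathbf G'(s)$ the element $h_s$ and the normalized factor $\Delta_s$. The restriction of $\Delta_s$ to $\tilde M'\times\tilde M$ is a transfer factor for $\mathbf M'$ with the embedding defined by $h_s$ [MW, I.3.3]. By [MW, I.6.3], the normalized factor for this embedding is $\tilde\lambda_{x_s}\Delta$. So the restriction is $c\,\tilde\lambda_{x_s}\Delta$ for a constant $c$. Transfer commutes with constant terms, so (FL) for the units of $G$ and of $M$ gives $c=1$.

Consequently, for a regular class function $f'$ on $\hat G'(s)h$, the term in (S) is
$$S^{\mathbf G'(s)}_{\mathbf M'}(\delta,f')=e_s(\delta)\,SI^{\tilde G'(s)}_{\tilde M'}\big(\delta,\ g\phi\mapsto f'(gh_s)\big),\tag{2}$$
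for any admissible choice of $x_s$. By (FL), the transfer of $f\in\mathcal H(G)$ is its restriction to $\hat G'(s)h$.

### 3.3. Computation of a weighted character

Let $\tilde L\in\mathcal L(\tilde M)$, and put $A=A_L^G$, $d=\dim A$ and $\mathcal A=\mathcal A^{\tilde G}_{\tilde L}$. Twisting by $\lambda\in\mathcal A^*_{\tilde L,\mathbb C}$ multiplies Satake parameters by an element $y_\lambda\in Z_L$. The rule $\beta(y_\lambda)=e^{-\langle\lambda,\beta\rangle}$ makes $X^*(A)$ a lattice in $\mathcal A$.

For $\beta\in X^*(A)$, let $\hat{\mathfrak g}_\beta$ be the corresponding weight space of $\hat{\mathfrak g}$. It is stable under $\hat L$ and $\phi$. For an automorphism $c$ of a vector space $E$, put
$$P_N(c,E)=\sum_{|n|\le N}q^{-|n|}\,\mathrm{tr}(c^n\mid E).$$
Let $\mathcal B$ be the set of linearly independent $d$-tuples $\boldsymbol\beta=(\beta_1,\dots,\beta_d)$ in $X^*(A)$, and put $\kappa_d=(-1/4)^d/d!$. Define two elements of $\mathcal H(L)$:
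$$\rho^G_{L,N}(c)=\kappa_d\sum_{\boldsymbol\beta\in\mathcal B}\mathrm{vol}(\mathcal A/\mathbb Z\boldsymbol\beta)\prod_jP_N(c,\hat{\mathfrak g}_{\beta_j}),$$
$$\rho^{G,\rm st}_{L,N}(c)=\kappa_d\,\mathrm{vol}(\mathcal A/X^*(A))\sum_{\boldsymbol\beta\in\mathcal B}\ \prod_jP_N(c,\hat{\mathfrak g}_{\beta_j}).$$
The sums are finite, and both elements equal $1$ when $L=G$. We use the second only when $\theta=1$.

**Lemma.** *Let $f\in\mathcal H(G)$ and $\gamma\in X_\delta(F)$. For all large $N$,*
$$J^{\tilde G}_{\tilde M}(\gamma,\omega,f)=\sum_{\tilde L\in\mathcal L(\tilde M)}I^{\tilde L}_{\tilde M}(\gamma,\omega,\rho^G_{L,N}f_L).$$

*Proof.* We recall the definitions from [W1, 2.7, 6.4]. Let $\tilde\pi$ be a tempered $\omega$-representation of $\tilde L(F)$ whose underlying representation $\pi$ is irreducible. Fix a parabolic space $\tilde Q_0$ with Levi component $\tilde L$. Let $J_{Q|Q_0}$ be the intertwining operators, and put $\mu_{Q|Q_0}=(J_{Q_0|Q}J_{Q|Q_0})^{-1}$. The $(\tilde G,\tilde L)$-family
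$$\mathcal M_{\tilde Q}(\Lambda)=\mu_{Q|Q_0}(\pi)^{-1}\mu_{Q|Q_0}(\pi_{\Lambda/2})\,J_{Q|Q_0}(\pi)^{-1}J_{Q|Q_0}(\pi_\Lambda)$$
defines an operator $\mathcal M_{\tilde L}$. The weighted character is
$$J_{\tilde L}(\tilde\pi,f)=\mathrm{tr}\big(\mathcal M_{\tilde L}\,\mathrm{Ind}(\tilde\pi,f)\big).$$
The piece of $\varphi_{\tilde L}(f)$ on a fibre of $\tilde H_{\tilde L}$ is characterized by its traces: these are the corresponding Fourier coefficients of $\lambda\mapsto J_{\tilde L}(\tilde\pi_\lambda,f)$. The distribution $I^{\tilde L}_{\tilde M}(\gamma,\omega,\cdot)$ depends only on the piece on the fibre of $\gamma$.

If $\pi$ is not spherical, the weighted character vanishes. Suppose $\pi$ is spherical with parameter $c$, and first in general position. The operator $\mathrm{Ind}(\tilde\pi,f)$ has its image in the line of $K$-fixed vectors. By the Gindikin–Karpelevich formula, $J_{Q|Q_0}(\pi)$ acts on this line by the product of the scalars
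$$j_\beta(c)=\frac{\det(1-q^{-1}c\mid\hat{\mathfrak g}_\beta)}{\det(1-c\mid\hat{\mathfrak g}_\beta)},$$
over the weights $\beta$ that are positive for $Q_0$ and negative for $Q$. Hence $\mathcal M_{\tilde Q}(\Lambda)$ acts by the product, over the same $\beta$, of the values at $x=\langle\Lambda,-\beta\rangle$ of
$$c_\beta(x)=\frac{j_\beta(e^xc)}{j_\beta(c)}\cdot\frac{j_\beta(c)\,j_{-\beta}(c)}{j_\beta(e^{x/2}c)\,j_{-\beta}(e^{-x/2}c)}.$$

The eigenvalues of $c$ on $\hat{\mathfrak g}_\beta$ have modulus $1$. By the Killing form, those on $\hat{\mathfrak g}_{-\beta}$ are their inverses. Put
$$\ell(u)=\frac{u}{1-u}-\frac{u/q}{1-u/q},\qquad\text{so that}\qquad \ell(u)+\ell(u^{-1})=-\sum_{n\in\mathbb Z}q^{-|n|}u^n.$$
Summing over the eigenvalues $u$ of $c$ on $\hat{\mathfrak g}_\beta$, we get
$$c_\beta'(0)=\tfrac12\sum_u\big(\ell(u)+\ell(u^{-1})\big)=-\tfrac12P_\infty(c,\hat{\mathfrak g}_\beta).$$

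We apply Arthur's formula for families of product type [A1, Lemma 7.1] to the restricted root system. It shows that $\mathcal M_{\tilde L}$ acts by $\sum\mathrm{vol}(\mathcal A/\mathbb Z\boldsymbol\beta)\prod_j c'_{\beta_j}(0)$, the sum being over the unordered bases of $\mathcal A$ made of $Q_0$-positive weights. Since $P_\infty(c,\hat{\mathfrak g}_\beta)$ is even in $\beta$, this scalar is $\rho^G_{L,\infty}(c)$. By continuity, for every spherical tempered $\pi$,
$$J_{\tilde L}(\tilde\pi,f)=\rho^G_{L,\infty}(c)\,\mathrm{tr}\,\tilde\pi(f_L).$$

The series converges uniformly. Its term $\prod_j\mathrm{tr}(c^{n_j}\mid\hat{\mathfrak g}_{\beta_j})$ is homogeneous of weight $\sum n_j\beta_j$ under $Z_L$. The $\beta_j$ are independent, and $f_L$ has finitely many homogeneous components. So only finitely many terms contribute to a given Fourier coefficient. For large $N$, the elements $\varphi_{\tilde L}(f)$ and $\rho^G_{L,N}f_L$ therefore have the same piece on the fibre of $\gamma$. Now apply 3.2(1). ∎

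### 3.4. An identity on the dual group

Let $\mathbf L'$ be an unramified elliptic datum for $\tilde L$, given by elements $s_1$ and $h$ as in 2.2. For $s\in s_1A$, write $\iota_L^G(s)$ for the coefficient of 2.2 relative to $\mathbf L'$. We regard $\rho^{G'(s),\rm st}_{L',N}$ as a function on $\hat L'h$, through the adjoint action on $\hat{\mathfrak g}'(s)=\mathrm{Lie}\,\hat G'(s)$.

**Lemma.** *For every $N$ and every $c\in\hat L'h$,*
$$\rho^G_{L,N}(c)=\sum_{s\in s_1A}\iota_L^G(s)\,\rho^{G'(s),\rm st}_{L',N}(c).$$

*Proof.* Since $s_1c=acs_1$, the automorphisms $c$ and $s_1$ of $\hat{\mathfrak g}$ commute. Decompose $\hat{\mathfrak g}_\beta=\bigoplus_u\hat{\mathfrak g}_{\beta,u}$ into eigenspaces for $s_1$. Each is stable under $c$. For $s=xs_1$ with $x\in A$, we have
$$\hat{\mathfrak g}'(s)_\beta=\hat{\mathfrak g}_{\beta,\,\beta(x)^{-1}}.$$

If $\mathbf G'(s)$ is elliptic, then $X^*(A_{L'}^{G'(s)})$ has index $\iota_L^G(s)^{-1}$ in $X^*(A)$. If it is not, the weights of $\hat{\mathfrak g}'(s)$ do not span $\mathcal A$. In both cases the term indexed by $s$ is
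$$\kappa_d\,\mathrm{vol}(\mathcal A/X^*(A))\sum_{\boldsymbol\beta\in\mathcal B}\ \prod_jP_N\big(c,\hat{\mathfrak g}_{\beta_j,\,\beta_j(x)^{-1}}\big).$$

Fix $\boldsymbol\beta$ and sum over $x$. The map $\boldsymbol\beta:A\to(\mathbb C^\times)^d$ is an isogeny of degree $\mathrm{vol}(\mathcal A/\mathbb Z\boldsymbol\beta)/\mathrm{vol}(\mathcal A/X^*(A))$. So each tuple of eigenvalues $(u_1,\dots,u_d)$ occurs exactly that many times. As $P_N(c,\cdot)$ is additive, we obtain the term of $\rho^G_{L,N}(c)$ indexed by $\boldsymbol\beta$. ∎

### 3.5. The result

**Proposition.** *The theorem of 2.5 holds when $F$ has characteristic zero.*

*Proof.* For a space $\tilde H$ with $\theta=1$, $a=1$ and standard Levi space $\tilde M'$, and for $f'\in\mathcal H(H)$, put
$$SJ^{\tilde H}_N(\delta,f')=\sum_{\tilde L'\in\mathcal L(\tilde M')}SI^{\tilde L'}_{\tilde M'}\big(\delta,\rho^{H,\rm st}_{L',N}f'_{L'}\big).$$
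We claim that for all large $N$,
$$J^{\tilde G}_{\tilde M}(\mathbf M',\delta,f)=\sum_s\iota(s)\,e_s(\delta)\,SJ^{\tilde G'(s)}_N(\delta,b_s(f)).\tag{1}$$

Apply the lemma of 3.3 to the finitely many classes in $X_\delta(F)$. Then apply (S) and (FL) to each $\tilde L$. The left side of (1) becomes
$$\sum_{\tilde L}\ \sum_{s_1\in s_0A_M^L}\iota_M^L(s_1)\,S^{\mathbf L'(s_1)}_{\mathbf M'}\big(\delta,(\rho^G_{L,N}f)|_{\hat L'(s_1)h}\big).$$
Insert the lemma of 3.4, and use the exact sequence $1\to A_L^G\to A_M^G\to A_M^L\to1$. We obtain
$$\sum_{(\tilde L,s)}\iota_M^L(s)\,\iota_L^G(s)\,S^{\mathbf L'(s)}_{\mathbf M'}\big(\delta,\rho^{G'(s),\rm st}_{L'(s),N}\,f|_{\hat L'(s)h}\big).\tag{2}$$
The sum runs over the pairs $(\tilde L,s)$, with $s\in s_0A_M^G$, for which both $\mathbf L'(s)$ and $\mathbf G'(s)$ are elliptic.

For such a pair, the above exact sequence maps by isogenies to the analogous one for $M'\subset L'(s)\subset G'(s)$. Degrees multiply, so $\iota_M^L(s)\iota_L^G(s)=\iota(s)$.

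For fixed $s$, the map $\tilde L\mapsto\tilde L'(s)$ is a bijection from the $\tilde L$ that occur onto the Levi spaces of $\tilde G'(s)$ containing $\tilde M'$. Indeed, its inverse sends $\tilde L'$ to the $\tilde L$ for which $\hat L$ is the centralizer of $Z(\hat L')^{\Gamma,\circ}$ in $\hat G$.

Finally, $h_s$ preserves a pinning of $\hat L'(s)$. So we may compute the term of (2) by 3.2(2), using $x_s$. This turns (2) into the right side of (1), and proves the claim.

Now apply (1) to the principal datum of a space with $\theta=1$ and $a=1$. It says that $SJ_N$ satisfies the recursion 2.5(2) for large $N$. By induction on $\dim H$, we get $SJ_N^{\tilde H}(\delta,f')=SJ^{\tilde H}_{\tilde M'}(\delta,f')$ for large $N$. Then (1) is the theorem. ∎

## 4. Reduction to characteristic zero

### 4.1. The hypotheses (continued)

From now on $F=k((\varpi))$. Let $\mathfrak o_0$ be the ring of Witt vectors of $k$. The pinned group $G$ and the automorphism $\theta$ are determined by combinatorial data, so they come from $\mathfrak o_0$.

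The same holds for $\tilde G$. Let $\mathfrak o'=k'[[\varpi]]$ be an unramified extension splitting $G$ and $z$. The group $1+\varpi\mathfrak o'$ is torsion-free, so
$$Z(G)(\mathfrak o')=Z(G)(k')\times\big(X_*(Z(G))\otimes(1+\varpi\mathfrak o')\big).$$
The second factor is cohomologically trivial, by its usual filtration. After changing $\epsilon$, we may therefore assume that $z$ has values in $Z(G)(k')$. We lift $z$ by Teichmüller representatives.

Keeping $a$, $s_0$, $h$ and the $x_s$, we obtain data as in 2.1 and 2.2 over every local field with residue field $k$. The condition on $\omega$ persists, since it says that the $\Gamma$- and $\theta$-fixed central cocharacters take the value $1$ on $a$.

By Macdonald's formula, the coefficients of $f\in\mathcal H(G)$ on the double cosets $K\lambda(\varpi)K$ are the same for all these fields.

### 4.2. A henselian ring

For $i\ge1$, let $\mathfrak o_i=\mathfrak o_0[\varpi_i]$ with $\varpi_i^{\,i}=p$, and let $F_i$ be its field of fractions. For $i\geq n$ we identify $\mathfrak o_i/\varpi_i^n$ with $\mathfrak o/\varpi^n$. Fix a non-principal ultrafilter on the integers. "Almost all $i$" means all $i$ in some member of it.

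We use the following *diagonal argument*. Suppose that for each $n$, conditions $C_1,\dots,C_n$ can be satisfied simultaneously for almost all $i$. Then there is a single sequence that satisfies each $C_n$ for almost all $i$. Indeed, at the index $i$, satisfy as many of the first $i$ conditions, in order, as possible.

Let $R$ be the ring of bounded sequences $x=(x_i)$ with $x_i\in F_i$, modulo equality for almost all $i$. Let $O\subset R$ be the valuation ring of integral sequences. The sets $\varpi^{-r}\mathfrak o/\varpi^n\mathfrak o$ are finite. So each $x\in R$ has a unique reduction $\bar x\in F$ such that, for every $n$, $x_i$ and $\bar x$ agree to precision $n$ for almost all $i$.

Reduction is a surjective homomorphism, and $O$ is the inverse image of $\mathfrak o$. If $\bar x\ne0$, then $x$ is a unit and $|x_i|=|\bar x|$ for almost all $i$. So $R$ is a local $\mathfrak o_0$-algebra with residue field $F$. It is henselian, by Newton's lemma in the fields $F_i$. In particular, $X(R)\to X(F)$ is surjective for every smooth $R$-scheme $X$.

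We have:

(1) *For $g\in G(R)$ and almost all $i$, the elements $g_i$ and $\bar g$ have the same Cartan invariant, and $H_{\tilde Q}(g_i)=H_{\tilde Q}(\bar g)$ for all $\tilde Q$.*

To see this, write $\bar g=\kappa_1\lambda(\varpi)\kappa_2$ or $\bar g=u\lambda(\varpi)\kappa_2$, and lift $\kappa_1$ or $u$ to $R$. An element of $G(R)$ reducing into $K$ lies in $G(O)$. So $g$ has a decomposition of the same form, with the same $\lambda$. This proves (1). It follows that $f$, $v_{\tilde M}$, $\tilde\lambda_y$ and $e_s$ take the same value at the reduction of an $R$-point as at almost all of its components.

Let $E/F$ be finite and separable. Present it by an Eisenstein polynomial over an unramified extension, and lift the coefficients to integral sequences. We obtain extensions $E_i/F_i$ with the same ramification index and residue field as $E/F$. The ring $R_E$ of bounded sequences in the $E_i$ is the finite étale local $R$-algebra with residue field $E$. Valuations of its units are again preserved.

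If $E/F$ is Galois, its group acts on $R_E$. It is thereby identified with $\mathrm{Gal}(E_i/F_i)$ for almost all $i$, compatibly with subfields and with the action on residue fields. The group $W(E/F)=W_F/I_E$ consists of the pairs $(\sigma,n)\in\mathrm{Gal}(E/F)\times\mathbb Z$ such that $\sigma$ induces the $n$-th power of Frobenius on the residue field. Hence
$$W(E/F)=W(E_i/F_i)\quad\text{for almost all } i.\tag{2}$$

A continuous cocycle of $W_F$ with values in a complex torus factors through some $W(E/F)$. By (2) it can be *transported* to $W_{F_i}$. The same holds for characters of the open subgroups of finite index.

### 4.3. Comparison of reciprocity maps

The following is a form of a theorem of Deligne [D]. We give a direct proof, using Neukirch's description of the reciprocity map [N, ch. IV].

**Lemma.** *Let $E/F$ be finite and separable, let $\chi$ be a character of $W_E$, and let $\chi_i$ be its transport. View them as characters of $E^\times$ and $E_i^\times$. For $x\in R_E^\times$, we have $\chi_i(x_i)=\chi(\bar x)$ for almost all $i$.*

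*Proof.* For unramified $\chi$ this is the preservation of valuations. So we may assume that $\chi$ has finite order, and factors through $\mathrm{Gal}(E'/E)$ with $E'/E$ abelian. Let $\sigma\in\mathrm{Gal}(E'/E)$ be the image of $\bar x$.

Lift $\sigma$ to an element of $\mathrm{Gal}(E'^{\,\rm nr}/E)$ of positive integral degree, and let $\Sigma$ be its fixed field. Then $\Sigma/E$ is finite, and $E'\Sigma/\Sigma$ is unramified with Frobenius restricting to $\sigma$. So the norm to $E$ of any uniformizer of $\Sigma$ maps to $\sigma$. The fields $\Sigma_i$ have the same properties.

Choose $\pi\in R_\Sigma$ reducing to a uniformizer. Then $\bar x/N_{\Sigma/E}(\bar\pi)$ is a norm from $E'$. The norm morphism $\mathrm{Res}_{R_{E'}/R_E}\mathbb G_m\to\mathbb G_m$ is smooth. By Hensel's lemma, $x=N_{\Sigma/E}(\pi)N_{E'/E}(y)$ for some $y\in R_{E'}^\times$. Hence $x_i$ maps to $\sigma$ for almost all $i$. ∎

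### 4.4. Comparison of pairings

**Lemma.** *Let $S_1\to S_2$ be a morphism of $R$-tori split by $R_E$, with $E/F$ Galois. Let*
$$x\in H^1\big(\mathrm{Gal}(E/F),S_1(R_E)\to S_2(R_E)\big),\qquad y\in H^1\big(W(E/F),\hat S_2\to\hat S_1\big).$$
*Then $\langle x_i,y\rangle=\langle\bar x,y\rangle$ for almost all $i$.*

*Proof.* Embed $S_1$ in a product $S_1'$ of copies of $\mathrm{Res}_{R_E/R}\mathbb G_m$, and let $S_2'=(S_1'\times S_2)/S_1$ be the pushout. The map from $(S_1\to S_2)$ to $(S_1'\to S_2')$ is a quasi-isomorphism, and so is its dual. Since the pairing is functorial, we may replace the first complex by the second.

Now $S_1'(R_E)$ is an induced module, so $x$ comes from a point $u\in S_2'(R)$. By [KS, A.3], the pairing is then the Langlands pairing of $u$ with the image $y'$ of $y$ in $H^1(W(E/F),\hat S_2')$, up to an inversion which is the same over every field.

Embed $S_2'$ in a product $S''$ of copies of $\mathrm{Res}_{R_E/R}\mathbb G_m$. The character of $S_2'(F)$ defined by $y'$ extends to $S''(F)$. So $y'$ is the image of a class in $H^1(W_F,\hat S'')$. This class, and its relation to $y'$, are defined on some larger group $W(E'/F)$, so they can be transported to the $F_i$. By functoriality we may replace $S_2'$ by $S''$. For $S''$, the Langlands pairing is given by Shapiro's lemma and the reciprocity map of $E$. We conclude by 4.3. ∎

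### 4.5. Comparison of transfer factors

Let $\delta\in\tilde M'(R)$ have strongly $\tilde G$-regular reduction $\bar\delta$. By Lemma 1 of 2.3, applied to $\tilde M'$, and by Hensel's lemma, $\delta$ is strongly $\tilde G$-regular over $R$. So are almost all the $\delta_i$. The scheme $X_\delta$ has $X_{\bar\delta}$ as its reduction and the $X_{\delta_i}$ as its components.

**Lemma.** *Let $\gamma\in X_\delta(R)$. For any choices made in 2.4 for $(\bar\delta,\bar\gamma)$, formula 2.4(1) is meaningful, and*
$$\Delta(\bar\delta,\bar\gamma)=\Delta(\delta_i,\gamma_i)\quad\text{for almost all } i.$$

*Proof.* Take $E/F$ Galois, large enough that all the choices are defined over $E$ and the $\chi_\alpha$ are trivial on $I_E$. We first lift the algebraic choices to $R_E$.

The element $\mu$ and the pair $(B_\gamma,T_\gamma)$ lift uniquely, by Lemma 1 of 2.3. The torus $T_\gamma$ is then defined over $R$. The element $g$ lifts because $M_{\rm SC}\to M/T$ is smooth.

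For the $a$-data, it suffices to treat one root in each orbit of $\Gamma\times\{\pm1\}$. For an asymmetric root, take any lift of $a_\alpha$ over the same subfield. For a symmetric root, let $\tau$ be the involution of its field of definition that sends $\alpha$ to $-\alpha$. The additive form of Hilbert's Theorem 90 gives $a_\alpha=x-\tau(x)$, also in characteristic $2$, and we lift $x$.

We can now form $\nu$, the $V(\sigma)$ and the $x_\alpha$ over $R_E$. The $x_\alpha$ are units, because $D^M(\gamma)$ is a unit. The rationality of the $x_\alpha$ and the cocycle relations for $(V,\nu_{\rm ad})$ are finitely many identities. They hold in almost every $E_i$, since these fields have characteristic zero. So they hold in $R_E$, and hence in $E$.

Next, transport the $\chi_\alpha$. The conditions defining $\chi$-data can be expressed by conjugation and transfer maps between subgroups of $W(E/F)$. So we obtain $\chi$-data over $F_i$. Under 4.2(2), the formulas defining $t$ over $F$ and over $F_i$ give the same function on $W(E/F)$. In particular $(t,s_{0,\rm ad})$ is a cocycle over $F$.

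The three factors of 2.4(1) now agree for almost all $i$, by 4.3, 4.2(1) and 4.4 respectively. ∎

Every pair over $F$ lifts to $R$, and $\Delta(\delta_i,\gamma_i)$ is independent of the choices. So $\Delta(\bar\delta,\bar\gamma)$ is independent of the choices too. Lifting $m\in M(F)$ also gives $\Delta(\bar\delta,m^{-1}\bar\gamma m)=\omega(m)\Delta(\bar\delta,\bar\gamma)$.

### 4.6. An equality of integrals

Let $X\subset\mathbb A^m_R$ be a smooth closed subscheme of pure relative dimension $d$, with a nowhere vanishing $d$-form $\eta$. For almost all $i$ we obtain a pair $(X_i,\eta_i)$ over $F_i$. The points of $X(R)$ are the bounded sequences of points of the $X_i(F_i)$.

**Lemma.** *Let $\psi_i$ and $\psi$ be complex functions on $X_i(F_i)$ and on $X(F)$. Assume that:*

*(a) for each $x\in X(R)$, we have $\psi_i(x_i)=\psi(\bar x)$ for almost all $i$;*

*(b) every sequence $(x_i)$ with $\psi_i(x_i)\neq0$ for almost all $i$ defines a point of $X(R)$.*

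*Then $\psi$ is locally constant with compact support, and for almost all $i$,*
$$\int_{X_i(F_i)}\psi_i\,|\eta_i|=\int_{X(F)}\psi\,|\bar\eta|.$$

*Proof.* By (b) and the diagonal argument, there is an $r$ such that $\psi_i$ is supported in $\varpi_i^{-r}\mathfrak o_i^m$ for almost all $i$. By (a) and the surjectivity of $X(R)\to X(F)$, the function $\psi$ is supported in $\varpi^{-r}\mathfrak o^m$.

For $x\in X(R)$, put
$$B_i(x,n)=X_i(F_i)\cap(x_i+\varpi_i^n\mathfrak o_i^m),\qquad B(x,n)=X(F)\cap(\bar x+\varpi^n\mathfrak o^m).$$
We claim that for every sufficiently large $n$, the following hold for almost all $i$:

(1) $\psi_i$ on $B_i(x,n)$ and $\psi$ on $B(x,n)$ are constant, equal to $\psi(\bar x)$;

(2) $B_i(x,n)$ and $B(x,n)$ have the same volume.

Suppose that (1) fails for $\psi_i$, for every $n$. The diagonal argument gives $x'\in X(R)$ with $\bar x'=\bar x$ and $\psi_i(x_i')\ne\psi(\bar x)$ for almost all $i$. This contradicts (a). The statement for $\psi$ follows by lifting the points of $B(x,n)$.

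For (2), translate $x$ to the origin. Since $O$ is a valuation ring, an element of $GL_m(O)$ carries the tangent space of $X$ to the span of the first $d$ coordinates. This change of coordinates preserves the balls. Write the coordinates as $(y',y'')$.

Near the origin, $X$ is defined by equations $y''=Q(y',y'')$, where $Q$ has coefficients in $R$ and no terms of degree $\le1$. There $\eta=e\,dy'$, where $e$ is a quotient of polynomials that are invertible at the origin. Only finitely many coefficients are involved, and they are bounded.

So for $n$ large, independently of $i$, the contraction principle shows that $B_i(x,n)$ is a graph over $\varpi_i^n\mathfrak o_i^d$, on which $|e_i|=|e_i(0)|$. The same holds over $F$. Both volumes are therefore $|\bar e(0)|q^{-nd}$, which proves (2).

Cover the compact set $X(F)\cap\varpi^{-r}\mathfrak o^m$ by finitely many disjoint balls $B(x,n)$ satisfying (1) and (2), with $n\ge-r$. For almost all $i$, the corresponding $B_i(x,n)$ are disjoint. They also cover $X_i(F_i)\cap\varpi_i^{-r}\mathfrak o_i^m$: a sequence of points outside them would define a point of $X(R)$ whose reduction lies in none of the balls. Summing over the balls proves the lemma. ∎

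### 4.7. Conclusion

Let $\bar\delta\in\tilde M'(F)$ be strongly $\tilde G$-regular, and let $f\in\mathcal H(G)$. Lift $\bar\delta$ to $\delta\in\tilde M'(R)$. Choose a generating invariant top form on the $R$-torus $T_\delta$, and use it to define the Haar measures on $T_{\bar\delta}(F)$ and on the $T_{\delta_i}(F_i)$. This is allowed, since the theorem is homogeneous in that measure.

On $M$ and $U$, use generating invariant forms over $\mathfrak o_0$. They define the measures of 2.1 up to constants that depend only on the groups over $k$.

We apply the lemma of 4.6 to $X=X_\delta\times U$ and to the functions
$$(\gamma,u)\longmapsto\Delta(\delta,\gamma)\,f(u^{-1}\gamma u)\,v_{\tilde M}(u).$$
Condition (a) follows from 4.5 and 4.2(1). For (b), the function $f$ is supported on a finite set of double cosets which does not depend on $i$. So if $f(u_i^{-1}\gamma_iu_i)\ne0$ for almost all $i$, the elements $u_i^{-1}\gamma_iu_i$ define a point of $\tilde G(R)$. This point lies in the image of the closed immersion of Lemma 2 of 2.3. Hence $(\gamma_i,u_i)$ defines a point of $X(R)$.

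The discriminants $D^G(\delta)$ and $D^M(\delta)$ are units, so their absolute values are preserved. We conclude that
$$J^{\tilde G}_{\tilde M}(\mathbf M',\bar\delta,f)=J^{\tilde G}_{\tilde M}(\mathbf M',\delta_i,f)\quad\text{for almost all } i.\tag{1}$$

Equality (1) applies in particular to the principal data of the finitely many spaces met in the recursion 2.5(2), starting from the $\tilde G'(s)$. The coefficients $\iota(s)$ and the maps $b_s$ do not depend on the field, and $e_s(\bar\delta)=e_s(\delta_i)$ for almost all $i$ by 4.2(1). By induction,
$$SJ^{\tilde G'(s)}_{\tilde M'}(\bar\delta,b_s(f))=SJ^{\tilde G'(s)}_{\tilde M'}(\delta_i,b_s(f))\quad\text{for almost all } i.\tag{2}$$

Choose one $i$ for which (1), (2) and the equalities $e_s(\bar\delta)=e_s(\delta_i)$ all hold. The identity of the theorem for $(F,\bar\delta,f)$ is then, term by term, the identity for $(F_i,\delta_i,f)$. The latter holds by 3.5, or directly by (FL) when $\tilde M=\tilde G$. This completes the proof of the theorem of 2.5. ∎
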